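\documentclass{amsart}
\usepackage{amssymb}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\E{{\mathbb E}}
\newcommand\tr{\operatorname{tr}}
\newcommand\T{^{\mathsf T}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{A Gap in the Growth of Groups with Many-Ended Schreier Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
  Grigorchuk conjectured that the growth $\gamma$ of a finitely
  generated group is either polynomial or at least $e^{\sqrt n}$. The
  conjecture is open even in its weak form, in which $\sqrt n$ is
  replaced by $n^\beta$ for some universal $\beta>0$.

  We prove the estimate
  $$e^{(n/\log n)^{1/6}}\precsim\gamma(n)$$
  for all groups that have a Schreier graph with at least three ends,
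  and for all groups of bounded-displacement permutations of $\Z$ that
  are not virtually abelian. The weak conjecture therefore holds for
  all subgroups of the topological full group of a minimal
  homeomorphism, a class that contains simple groups of intermediate
  growth.
\end{abstract}
\maketitle

\section{Introduction}
By Gromov's theorem~\cite{gromov}, a finitely generated group of
polynomial growth is virtually nilpotent. Grigorchuk, who found the
first groups of intermediate growth~\cite{grig84}, conjectured that
every other finitely generated group grows at least like $e^{\sqrt n}$;
see~\cite{grig90} for this \emph{Gap Conjecture}, and~\cite{grig26} for
a recent discussion. Bartholdi~\cite{bartholdi} showed that
Grigorchuk's $2$-group lies strictly above the conjectured threshold,
as had been announced by Leonov, and Erschler and Zheng~\cite{ez}
determined its growth exponent.

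For arbitrary groups much less is known. No bound of the form
$e^{n^\beta}$ is available, and the general estimate of Shalom and
Tao~\cite{st} is $n^{(\log\log n)^c}$. The conjecture is true for
residually nilpotent groups~\cite{grig89,lm}. Wilson~\cite{wilson}
obtained a gap with exponent $1/6$ for residually soluble groups, and
further classes of residually finite groups were treated by Eberhard,
Maini, Sabatini and Tracey~\cite{emst}. These results all rest on finite
or soluble quotients, so they say nothing about simple groups.

In this paper we obtain a gap from a geometric hypothesis on one action
of the group.
\begin{thm}\label{thm:ends}
  Let $G$ be a finitely generated group that has a Schreier graph with
  at least three ends. Then its growth satisfies
  \begin{equation}\label{eq:gap}
    \gamma(n)\succsim e^{(n/\log n)^{1/6}}.
  \end{equation}
\end{thm}
Two ends are not enough, as $\Z$ shows. Nor can one hope for exponential
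growth, as one has for a many-ended Cayley graph: the graph of germs of
Grigorchuk's group at its singular point has four ends. See~\cite{mnz}
for the ends of such graphs, and~\cite{erschler} for the earlier use of
germs and random walks in lower bounds on growth.

Let $W(\Z)$ be the group of permutations of $\Z$ that move all points by
a bounded amount. Our second result is a dichotomy for all of its
finitely generated subgroups.
\begin{thm}\label{thm:wobbling}
  A finitely generated subgroup of $W(\Z)$ is either virtually abelian
  or satisfies~\eqref{eq:gap}.
\end{thm}
The topological full group of a minimal homeomorphism of the Cantor set
embeds in $W(\Z)$, through its action on an orbit. Among the subgroups
of such groups are the Grigorchuk groups~\cite{mattebon} and
Nekrashevych's simple torsion groups of intermediate
growth~\cite{nekrashevych}. To our knowledge, Theorem~\ref{thm:wobbling}
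is the first gap of the form $e^{n^\beta}$ for a subgroup-closed class
that contains simple groups of intermediate growth.

Our exponent falls short of the conjectured $1/2$. In particular we do
not decide, even in these classes, the question recalled
in~\cite{bartholdi} of whether some group has growth exactly
$e^{\sqrt n}$.

Both theorems follow from a principle of unique continuation,
Proposition~\ref{prop:uc}: if $G$ grows slowly, then a harmonic function
of bounded gradient on a Schreier graph cannot die out along an end
unless it is constant. The proof compares determinants of harmonic
functions at several scales, in the manner of Colding and
Minicozzi~\cite{cm}, Li~\cite{li} and Kleiner~\cite{kleiner}. It also
uses the bound on gradients by entropy found in~\cite{ek,bdky,ozawa}.
Kleiner's comparison needs a number of functions that is a power of the
volume doubling constant, and in our setting such a number could be
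exponential in $\log\gamma$. The main new point is
Lemma~\ref{lem:contract}, in which the number of functions and the ratio
of the scales are both polynomial in $\log\gamma$.

\section{Growth of Groups and Random Walks}
Throughout, $G$ is generated by a finite set $S$ with $S=S^{-1}$ and
$1\in S$. We write $|g|$ for the word length and
$\gamma(r)=\#\{g\in G\mid|g|\le r\}$ for the growth. The notation
$\gamma\succsim\delta$ means that $\delta(n)\le\gamma(Kn)$ for some $K$
and all large $n$. The letter $C$ denotes constants that depend only on
$\#S$.

\begin{defn}
  The group $G$ is \emph{slow} if it does not satisfy~\eqref{eq:gap}.
\end{defn}
A slow group has subexponential growth, so the following result of
Rosset~\cite{rosset}, which extends a lemma of Milnor, applies to it.
(He states it for soluble quotients; pass to a subgroup of finite
index.)
\begin{lem}\label{lem:rosset}
  If $G$ has subexponential growth and $G/N$ is virtually abelian, then
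  $N$ is finitely generated.
\end{lem}

Let $Z_t=s_1\cdots s_t$ be the random walk whose steps $s_i$ are
independent and uniform in $S$. Its law is $\mu_t$, and the law of
$gZ_t$ is $g\mu_t$. The next lemma collects two standard consequences of
a bound on the growth at one radius.

\begin{lem}\label{lem:walk}
  Let $R$ be large enough in terms of $\#S$, and let $h$ satisfy
  \begin{equation}\label{eq:h}
    \log\gamma(R)\le h,\qquad(\log R)^2\le h.
  \end{equation}
  Let $r\le R$, and suppose that $t=\lfloor r^2/16h\rfloor$ is at least
  $1$. Then
  \begin{enumerate}
  \item the probability that $|Z_j|\ge r/2$ for some $j\le t$ is at most
    $R^{-10}$;
  \item $\|\sqrt{g\mu_t}-\sqrt{g'\mu_t}\|_2^2\le C|g^{-1}g'|^2h/t$ for
    all $g,g'\in G$.
  \end{enumerate}
\end{lem}
\begin{proof}
  The Varopoulos--Carne inequality~\cite{carne} states that
  $\mu_j(g)\le2e^{-|g|^2/2j}$. Summing it over $j\le t$ and over the
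  sphere of radius $\lceil r/2\rceil$ bounds the probability in~(1) by
  $2te^he^{-2h}\le R^{-10}$.

  It follows that the entropy $H_t$ of $\mu_t$ is at most
  $\log2+h+R^{-10}t\log\#S\le2h$. The increment $H_{t+1}-H_t$ is the
  mutual information of $Z_1$ and $Z_{t+1}$. It is non-increasing in
  $t$, hence at most $2h/t$. Now $\mu_{t+1}$ is the average of the
  $s\mu_t$, and the relative entropy $\mathrm{KL}(p\|q)$ is at least
  $\|\sqrt p-\sqrt q\|_2^2$, so
  $$\frac{2h}t\ge\frac1{\#S}\sum_{s\in S}\mathrm{KL}(s\mu_t\|\mu_{t+1})
  \ge\frac1{\#S}\sum_{s\in S}\|\sqrt{s\mu_t}-\sqrt{\mu_{t+1}}\|_2^2.$$
  Since $1\in S$, this gives
  $\|\sqrt{s\mu_t}-\sqrt{\mu_t}\|_2^2\le Ch/t$ for all $s\in S$. Left
  invariance and the triangle inequality yield~(2).
\end{proof}

\section{Schreier Graphs}
A \emph{Schreier graph} of $G$ is a transitive right $G$-set $X$, with
an edge $(x,s)$ from $x$ to $xs$ for all $x\in X$ and $s\in S$. Its
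metric is written $d$. A subset $A\subset X$ has \emph{finite boundary}
if only finitely many edges leave it. The graph has at least $k$ ends if
and only if it contains $k$ disjoint infinite sets with finite boundary.
An \emph{isomorphism} between subsets $A\subset X$ and $A'\subset X'$ of
two Schreier graphs is a bijection $\phi$ such that $xs=y$ is equivalent
to $\phi(x)s=\phi(y)$, for all $x,y\in A$ and $s\in S$.

The \emph{gradient} of $u:X\to\R$ is $\nabla u(x,s)=u(xs)-u(x)$. The
function $u$ is \emph{harmonic} if $\sum_s\nabla u(x,s)=0$ for all $x$.
Its \emph{energy on $A$} is the sum of $\nabla u(x,s)^2$ over the edges
with both endpoints in $A$.

We obtain harmonic functions by sending an electric current from one end
to another. Let $A$ have finite boundary, with both $A$ and
$X\setminus A$ infinite. Exhaust $X$ by finite connected sets
$F_1\subset F_2\subset\cdots$, and choose points $a_n\in F_n\cap A$ and
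$b_n\in F_n\setminus A$ that tend to infinity. Let $u_n:F_n\to\R$ vanish
at a fixed base point and solve
\begin{equation}\label{eq:kirchhoff}
  \sum_{s:\,xs\in F_n}\big(u_n(x)-u_n(xs)\big)=1_{x=a_n}-1_{x=b_n}.
\end{equation}
Summing over $x\in E$, for a subset $E$ of $F_n$, gives
\begin{equation}\label{eq:flux}
  \sum_{x\in E,\ xs\in F_n\setminus E}\big(u_n(x)-u_n(xs)\big)
  =1_E(a_n)-1_E(b_n).
\end{equation}
If $E=\{u_n>c\}$, all terms on the left are positive, so
$|\nabla u_n|\le1$. A subsequence of $(u_n)$ therefore converges
pointwise. We call its limit $u$ a \emph{potential}.

\begin{lem}\label{lem:potential}
  A potential $u$ has the following properties.
  \begin{enumerate}
  \item It is harmonic and not constant, and $|\nabla u|\le1$.
  \item For any reals $\alpha>\beta$, only finitely many edges $(x,s)$
    satisfy $u(x)=\alpha$ and $u(xs)=\beta$.
  \item It has finite energy on every set $B$ with finite boundary that
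    contains none of the points $a_n,b_n$.
  \item Suppose that $A$ is connected, and is identified by an
    isomorphism with a subset, of infinite complement, of a second
    Schreier graph $X'$. Then potentials $u$ on $X$ and $u'$ on $X'$ can
    be chosen so that $u-u'$ has finite energy on $A$.
  \end{enumerate}
\end{lem}
\begin{proof}
  Harmonicity follows from~\eqref{eq:kirchhoff}. For $E=F_n\cap A$ the
  sum in~\eqref{eq:flux} eventually runs over a fixed finite set of
  edges and equals $1$, so $u$ is not constant. For $E=\{u_n>c\}$ with
  $\beta<c<\alpha$, it shows that there are at most $1/(\alpha-\beta)$
  edges as in~(2).

  The energy of any function $w$ on a finite set $F$ equals
  $$2\sum_{x\in F}w(x)\sum_{s:\,xs\in F}\big(w(x)-w(xs)\big).$$
  Take $w=u_n$ and $F=F_n\cap B$. The inner sum vanishes unless $x$ is
  one of the finitely many points of $B$ with a neighbour outside $B$,
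  and the terms at these points are bounded. The energy is thus bounded
  independently of $n$, which proves~(3).

  For~(4), exhaust $A$ by finite connected sets $A_n$ that contain all
  points of $A$ with a neighbour outside $A$. In each of the two graphs
  let $F_n$ consist of $A_n$ and of the points outside $A$ at distance
  at most $n$ from $A$. Use the same points $a_n$ and the same
  subsequence in both graphs. The sources at $a_n$ cancel in
  $w=u_n-u_n'$, so the previous argument applies to $w$ on $F=A_n$.
\end{proof}

\section{The Growth of $G$}
All our lower bounds are derived from the following statement, whose
proof occupies Sections~\ref{sec:det} and~\ref{sec:triangular}.

\begin{prop}\label{prop:uc}
  Let $X$ be a Schreier graph of a slow group, and let $A\subset X$ be
  an infinite set with finite boundary. Then every harmonic function on
  $X$ that has bounded gradient, and finite energy on $A$, is constant.
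\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:ends}]
  Let $A_1,A_2,A_3$ be disjoint infinite sets with finite boundary, and
  construct a potential with $a_n\in A_1$ and $b_n\in A_2$. By
  Lemma~\ref{lem:potential} it is harmonic, not constant, of bounded
  gradient and of finite energy on $A_3$. Hence $G$ is not slow.
\end{proof}

For a slow group, a two-ended Schreier graph is determined by either of
its ends:

\begin{cor}\label{cor:extend}
  Let $X,X'$ be Schreier graphs of a slow group. Let $A\subset X$ and
  $A'\subset X'$ be infinite connected sets with finite boundary and
  infinite complement. Then every isomorphism $\phi:A\to A'$ extends to
  an isomorphism $X\to X'$.
\end{cor}
\begin{proof}
  The set $\Delta=\{(x,\phi(x))\mid x\in A\}$ lies in one orbit $Y$ of
  the diagonal action on $X\times X'$, and has finite boundary in $Y$.
  Let $u,u'$ be given by Lemma~\ref{lem:potential}(4). The function
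  $(x,x')\mapsto u(x)-u'(x')$ on $Y$ is harmonic, has bounded gradient
  and has finite energy on $\Delta$. By Proposition~\ref{prop:uc} it is
  constant.

  Fix an edge $(x,s)$ of $X$ with $u(x)>u(xs)$. The points $x'$ with
  $(x,x')\in Y$ then all give the same pair of values $u'(x')>u'(x's)$,
  so there are finitely many of them by Lemma~\ref{lem:potential}(2).
  The covering $\pi:Y\to X$ therefore has finite degree. If this degree
  exceeded $1$, then
  $$\Delta,\qquad\pi^{-1}(A)\setminus\Delta,\qquad
  \pi^{-1}(X\setminus A)$$
  would be disjoint infinite sets with finite boundary, contrary to
  Theorem~\ref{thm:ends}. So $Y\to X$ is bijective, and by symmetry so
  is $Y\to X'$. The set $Y$ is the graph of the required extension.
\end{proof}

\section{Permutations of Bounded Displacement}
Fix an integer $m\ge1$. A \emph{configuration} is a subset of $\Z$ with
a $G$-action in which each generator moves each point by at most $m$. It
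can be recorded as a bi-infinite word over a finite alphabet, so the
configurations form a compact space on which $\Z$ acts by translations.
A \emph{line} is a transitive configuration that is unbounded in both
directions. Note that an orbit meets every interval of $m$ consecutive
integers that lies between two of its points.

Say that a Schreier graph $Y$ \emph{occurs in} $X$ if every ball of $Y$
is isomorphic, centre to centre, to a ball of the same radius in $X$.
This relation is transitive. If $X$ is a transitive configuration, then
every orbit of a limit of translates of $X$ occurs in $X$.

\begin{lem}\label{lem:line}
  Let $X$ be an infinite transitive configuration. There are a line $Y$
  occurring in $X$ and a constant $K$ such that $d(p,q)\le K$ for all
  $p,q\in Y$ with $|p-q|\le m$.
\end{lem}
\begin{proof}
  Consider a limit of translates of an infinite transitive
  configuration, and suppose that these translates extend further and
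  further on both sides of $0$. For every $n$ the limit contains a path
  that crosses $[-n,n]$, and all these paths meet $[0,m)$. One of its
  orbits is therefore a line. In particular some line occurs in $X$.

  Let $\rho(Y)=\lim_n\max_a\#(Y\cap[a,a+n))/n$ be the upper density of a
  configuration. Among the lines occurring in $X$, choose $Y$ such that
  $\rho(Y)$ exceeds the infimum by less than $1/m$. We claim that every
  limit $L$ of translates of $Y$ is transitive. It has no finite orbit,
  and one of its orbits $L_1$ is a line. Suppose that there is another
  orbit $L_2$, say unbounded to the right. Far enough to the right,
  $L_2$ meets every interval of $m$ integers. Translating $L_1$ further
  and further to the left, we then obtain in the limit a line that
  occurs in $X$ and has upper density at most $\rho(Y)-1/m$. This
  contradicts the choice of $Y$.

  If no constant $K$ existed, some limit of translates of $Y$ would
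  contain two points at infinite distance from each other, contrary to
  the claim.
\end{proof}

For such a line $Y$, and for all limits of its translates, we have
\begin{equation}\label{eq:bilip}
  |p-q|/m\le d(p,q)\le K|p-q|.
\end{equation}
These graphs therefore have two ends. The next proof adapts the
classical argument that an infinite subshift contains two distinct words
that agree on a half-line.

\begin{lem}\label{lem:periodic}
  If $G$ is slow and $Y$ is as in Lemma~\ref{lem:line}, then $G$ acts on
  $Y$ through a virtually abelian quotient.
\end{lem}
\begin{proof}
  It suffices to show that the group $\Gamma$ of automorphisms of the
  $G$-set $Y$ has finitely many orbits, say $k$. Indeed $\Gamma$ acts
  freely, so it then has two ends and is virtually cyclic, and the image
  of $G$ lies in its centralizer $\Gamma\wr\operatorname{Sym}(k)$.

  Call $y,y'\in Y$ \emph{$r$-similar} if $yg=yg'$ is equivalent to
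  $y'g=y'g'$ whenever $|g|,|g'|\le r$. Then $\phi(yg)=y'g$ defines a
  bijection between the balls of radius $r$ around $y$ and $y'$, and
  \begin{equation}\label{eq:commute}
    \phi(zs)=\phi(z)s\qquad\text{if }d(y,z)<r\text{ and }s\in S.
  \end{equation}
  There are finitely many classes of $r$-similarity, and two points that
  are $r$-similar for all $r$ lie in one $\Gamma$-orbit.

  Suppose that $\Gamma$ has infinitely many orbits. Then for arbitrarily
  large $r$ there are $y,y'$ that are $r$-similar but not
  $(r+1)$-similar. After exchanging them if necessary, we find $p,q$ in
  the domain of $\phi$ and $s,s'\in S$ with
  \begin{equation}\label{eq:defect}
    ps=qs',\qquad\phi(p)s\ne\phi(q)s'.
  \end{equation}
  By~\eqref{eq:commute} we have $d(y,p)\ge r-2$. Translate, and reflect
  if necessary, so that $y<p=0$. Then $y\to-\infty$ as $r\to\infty$.

  Set $M=(K+2)m$ and $M'=M+Km$. If $z\in Y\cap[y,-M]$, then a geodesic
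  from $y$ to $p$ contains a point $z'$ with $|z-z'|\le m$. As
  $d(z',p)\ge K+1$ and $d(z,z')\le K$, we get $d(y,z)<r$.
  So~\eqref{eq:commute} holds on $Y\cap[y,-M]$. The map $\phi$ also
  respects the edges of geodesics from $p$ and from $q$ to $y$.
  By~\eqref{eq:bilip}, these geodesics enter $(-\infty,-M']$ after a
  bounded number of steps.

  Now let $r\to\infty$ along a subsequence on which $q,s,s'$ and these
  two initial segments are constant. We may assume that the translated
  copies of $Y$ converge to a line $L$, and that the rooted graphs
  $(Y,\phi(p))$ converge to a two-ended graph $L'$. The set
  $L\cap(-\infty,-M']$ lies in a single connected component $A$ of
  $L\cap(-\infty,-M]$, and $A$ has finite boundary and one end. The
  union of $A$ with the two initial segments is connected by edges that
  $\phi$ respects, so the maps $\phi$ converge on it to a map into $L'$.
  The limit, still written $\phi$, satisfies~\eqref{eq:defect} and is an
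  isomorphism from $A$ to $\phi(A)$. The set $\phi(A)$ has finite
  boundary and one end, so its complement in $L'$ is infinite.

  By Corollary~\ref{cor:extend}, $\phi|_A$ extends to an isomorphism
  $\psi:L\to L'$. Following the two segments we get $\psi(p)=\phi(p)$
  and $\psi(q)=\phi(q)$, which contradicts~\eqref{eq:defect}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wobbling}]
  Let $G\le W(\Z)$ be slow, and let $m$ bound the displacements of its
  generators. Consider a configuration that contains $0$, and let $X$ be
  the orbit of $0$. We claim that $0$ is fixed by a finitely generated
  normal subgroup $N$ of $G$ with virtually abelian quotient.

  If $X$ is finite, take the kernel of the action on $X$. Otherwise let
  $N$ be the kernel of the action on the line $Y$ of
  Lemma~\ref{lem:line}. By Lemmata~\ref{lem:periodic}
  and~\ref{lem:rosset}, $G/N$ is virtually abelian and $N$ is finitely
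  generated. Since $Y$ occurs in $X$, the generators of $N$ fix a common
  point of $X$. Since $N$ is normal, it fixes all of $X$. This proves
  the claim.

  The condition that a given finitely generated subgroup fix $0$ is
  open in the compact space of configurations containing $0$. Hence
  finitely many subgroups $N_1,\dots,N_k$ as in the claim suffice for
  all of these configurations. Applying this to the translates of the
  given action, we see that every point of $\Z$ is fixed by some $N_i$.
  So $\bigcap N_i=1$, and $G$ embeds in the virtually abelian group
  $\prod G/N_i$.
\end{proof}

\section{Determinants of Harmonic Functions}\label{sec:det}
We turn to the proof of Proposition~\ref{prop:uc}. In this section
$u_1,\dots,u_D$ are arbitrary harmonic functions on $G$ itself, with
$|\nabla u_i|\le1$. To an edge $e=(g,s)$ we attach the column vector
$$\xi(e)=(\nabla u_1(e),\dots,\nabla u_D(e))\T\in\R^D.$$
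Let $E(r)$ be the set of edges $(g,s)$ with $|g|\le r$. For a
probability measure $\nu$ on $E(r)$ and for $\lambda>0$, set
$$Q_\nu=\sum_e\nu(e)\,\xi(e)\xi(e)\T,\qquad
\Phi(r,\lambda)=\max_\nu\det(\lambda I+Q_\nu)^{1/D}.$$
The quantity $\Phi$ measures how independent the gradients are on the
ball of radius $r$. We shall use the inequality
\begin{equation}\label{eq:amgm}
  (\det P/\det B)^{1/D}\le\tr(PB^{-1})/D
\end{equation}
for positive definite matrices $P$ and $B$, which is the inequality of
arithmetic and geometric means. As $\tr Q_\nu\le D$, it gives
$\Phi(r,1)\le2$ for every $r$.

When $D$ is much larger than $\log\gamma$, independence is lost on
passing to a smaller ball:

\begin{lem}\label{lem:contract}
  Let $R$ be large enough in terms of $\#S$, and let $h$
  satisfy~\eqref{eq:h}. Suppose that $D\le R$, that $\lambda\ge1/R$ and
  that
  $$r\ge1,\qquad rh\sqrt{D\log R}\le r'\le R.$$
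  Then, with $\kappa=h/D$ and a constant $C_0$ that depends only on
  $\#S$,
  $$\Phi(r,\kappa\lambda)\le C_0\kappa\,\Phi(r',\lambda).$$
\end{lem}
\begin{proof}
  Set $t=\lfloor r'^2/16h\rfloor$, so that
  \begin{equation}\label{eq:t}
    \tfrac1{32}r^2hD\log R\le t\le R^2.
  \end{equation}
  We apply Lemma~\ref{lem:walk} with the radius $r'$.

  \emph{A reference matrix.} Let $\nu'$ attain the maximum in
  $\Phi(r',\lambda)$, and put $B_0=\lambda I+Q_{\nu'}$. The logarithm of
  the determinant cannot increase when $\nu'$ is moved towards the point
  mass at an edge $e\in E(r')$. Differentiating, we obtain the
  Kiefer--Wolfowitz inequality~\cite{kw}
  \begin{equation}\label{eq:kw}
    \xi(e)\T B_0^{-1}\xi(e)\le\tr(Q_{\nu'}B_0^{-1})\le D
    \qquad\text{for all }e\in E(r').
  \end{equation}
  Let $\nu''$ be the law of the edge $(Z_j,s_{j+1})$, with $j$ uniform
  in $\{0,\dots,t-1\}$, conditioned to lie in $E(r')$. Put
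  $$B=2\lambda I+Q_{\nu'}+Q_{\nu''}.$$
  Considering the measure $(\nu'+\nu'')/2$, we see that
  $(\det B)^{1/D}\le2\Phi(r',\lambda)$. We shall prove that on the
  smaller ball~\eqref{eq:kw} improves to
  \begin{equation}\label{eq:claim}
    \xi(e)\T B^{-1}\xi(e)\le Ch\qquad\text{for all }e\in E(r).
  \end{equation}
  This implies the lemma. Indeed for every $\nu$ on $E(r)$ it gives
  $$\tr\big((\kappa\lambda I+Q_\nu)B^{-1}\big)\le\kappa D+Ch
  =(C+1)\kappa D,$$
  and~\eqref{eq:amgm} applies.

  \emph{Normalized functions.} Let $c\in\R^D$ satisfy $c\T Bc\le1$, and
  consider the harmonic function $v=\sum c_i(u_i-u_i(1))$, whose
  gradient is $\nabla v(e)=c\T\xi(e)$. Inequality~\eqref{eq:claim} says
  that $\nabla v(e)^2\le Ch$ on $E(r)$ for every such $c$.

  From~\eqref{eq:kw} and $B\ge B_0$ we get $|\nabla v|\le\sqrt D$ on
  $E(r')$. From $B\ge\lambda I$ we get
  $|\nabla v|\le\sqrt{D/\lambda}\le R$ on all edges. Since $v(Z_j)$ is a
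  martingale starting at $0$, Lemma~\ref{lem:walk}(1) gives
  \begin{equation}\label{eq:var}
    \E\,v(Z_t)^2=\sum_{j<t}\E\,\nabla v(Z_j,s_{j+1})^2
    \le t\,c\T Q_{\nu''}c+tR^{-10}R^2\le2t.
  \end{equation}

  \emph{Change of starting point.} We next show that
  \begin{equation}\label{eq:varg}
    \E\,v(gZ_t)^2\le Ct\qquad\text{whenever }|g|\le r+1.
  \end{equation}
  Write $p=g\mu_t$ and $U=\{y\in G\mid p(y)>4\mu_t(y)\}$. The complement
  of $U$ contributes at most $8t$ to $\sum v^2p$, by~\eqref{eq:var}. On
  $U$ we have $\sqrt p\le2(\sqrt p-\sqrt{\mu_t})$, so
  Lemma~\ref{lem:walk}(2) and~\eqref{eq:t} give
  $$p(U)\le\frac{Cr^2h}t\le\frac C{D\log R}.$$
  Stop the martingale $v(gZ_j)-v(g)$ when $|Z_j|$ first reaches $r'/2$.
  Until then $|gZ_j|\le r'$, so its increments are at most $\sqrt D$ in
  absolute value. By Azuma's inequality, its absolute value at time $t$
  exceeds $\sqrt{20tD\log R}$ with probability at most $2R^{-10}$. It is
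  stopped by time $t$ with probability at most $R^{-10}$. Moreover
  $v(g)^2\le(r+1)^2D\le tD$. Therefore
  $$v(gZ_t)^2\le CtD\log R$$
  outside an event of probability at most $3R^{-10}$. On that event we
  still have $|v(gZ_t)|\le R(r+1+t)\le2R^3$. The contribution of $U$ to
  $\sum v^2p$ is thus at most
  $$p(U)\cdot CtD\log R+12R^{-4}\le Ct,$$
  and~\eqref{eq:varg} is proved.

  \emph{The gradient.} Let $e=(g,s)\in E(r)$, and write $p=g\mu_t$ and
  $q=gs\mu_t$. By harmonicity, $\nabla v(e)=\sum v\,(q-p)$. The
  Cauchy--Schwarz inequality, Lemma~\ref{lem:walk}(2)
  and~\eqref{eq:varg} now give
  $$\nabla v(e)^2\le\|\sqrt q-\sqrt p\|_2^2\cdot
  2\sum v^2(p+q)\le\frac{Ch}t\cdot Ct,$$
  which is~\eqref{eq:claim}.
\end{proof}

\section{Construction of a Triangular System}\label{sec:triangular}
A harmonic function that dies out along an end has many translates whose
gradients form an almost triangular matrix. The determinant of such a
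matrix is bounded below by an argument familiar from least squares
estimation (see~\cite{lw}), often called the elliptical potential lemma.

\begin{lem}\label{lem:triangular}
  Let $M$ be a real $D\times D$ matrix and let $a,\delta>0$. Suppose
  that $|M_{jj}|\ge a$ and $\sum_{i>j}M_{ij}^2\le\delta$ for all $j$.
  Then
  $$\det(\delta I+MM\T)^{1/D}\ge a^2/2.$$
\end{lem}
\begin{proof}
  Let $m_i\T$ be the $i$th row of $M$, and set
  $B_j=\delta I+\sum_{i>j}m_im_i\T$ for $0\le j\le D$. The $j$th
  diagonal entry of $B_j$ is at most $2\delta$, so the Cauchy--Schwarz
  inequality gives $a^2\le2\delta\,m_j\T B_j^{-1}m_j$. Hence
  $$\frac{\det B_{j-1}}{\det B_j}=1+m_j\T B_j^{-1}m_j
  \ge\frac{a^2}{2\delta}.$$
  Multiply these inequalities, noting that $\det B_D=\delta^D$ and
  $\det B_0=\det(\delta I+M\T M)=\det(\delta I+MM\T)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:uc}]
  Let $u$ be a non-constant harmonic function on $X$ with
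  $|\nabla u|\le1$ and with finite energy on $A$. We prove that $G$
  satisfies~\eqref{eq:gap}.

  Choose an edge $(o,s)$ with $a=|\nabla u(o,s)|>0$, and an integer
  $K>4C_0^2/a^2$. Then choose an integer $L$ so large that all edges
  leaving $A$ have both endpoints at distance less than $L$ from $o$,
  and that
  \begin{equation}\label{eq:tail}
    \sum_{x\in A,\ d(o,x)\ge L}\nabla u(x,s)^2\le\frac1K.
  \end{equation}
  These constants are now fixed. For large $R$, set
  $$h=\left\lfloor\Big(\frac R{LK^2\log R}\Big)^{1/6}\right\rfloor,
  \qquad D=Kh^2,\qquad\kappa=\frac hD,$$
  so that $D\kappa^2=1/K$. It is enough to show that
  $\log\gamma(R)>h$. We suppose the contrary, so that~\eqref{eq:h}
  holds.

  Take a geodesic from $o$ to a point of $A$ at distance at least $LD$,
  and for $1\le i\le D$ let $x_i$ be its point at distance $Li$ from
  $o$. Then $x_i\in A$, by the choice of $L$. Choose $g_i\in G$ of
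  length $Li$ with $x_ig_i=o$, and define
  $$u_i(g)=u(x_ig),\qquad e_j=(g_j,s),\qquad
  M_{ij}=\nabla u_i(e_j)=\nabla u(x_ig_j,s).$$
  The $u_i$ are harmonic functions on $G$ with $|\nabla u_i|\le1$, and
  $|M_{jj}|=a$. If $i>j$, then $x_ig_j$ is joined to $x_i$ by a path of
  length $Lj$. This path stays at distance at least $L$ from $o$, and
  hence in $A$. For fixed $j$ the points $x_ig_j$ are distinct, because
  $g_j$ acts as a permutation. So~\eqref{eq:tail} gives
  $\sum_{i>j}M_{ij}^2\le1/K$.

  Let $r_0=LD$, and let $\nu$ be the average of the point masses at
  $e_1,\dots,e_D\in E(r_0)$. Then $Q_\nu=MM\T/D$, and
  Lemma~\ref{lem:triangular} with $\delta=1/K$ yields
  $$\Phi(r_0,\kappa^2)\ge\frac1D\det\Big(\frac1KI+MM\T\Big)^{1/D}
  \ge\frac{a^2}{2D}.$$

  On the other hand, set $r_1=r_0h\sqrt{D\log R}$ and
  $r_2=r_1h\sqrt{D\log R}$. Then $r_2=LK^2h^6\log R\le R$, and also
  $D\le R$ and $\kappa\ge1/R$. Two applications of
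  Lemma~\ref{lem:contract} give
  $$\Phi(r_0,\kappa^2)\le C_0\kappa\,\Phi(r_1,\kappa)
  \le C_0^2\kappa^2\,\Phi(r_2,1)\le\frac{2C_0^2}{KD}.$$
  The two estimates force $K\le4C_0^2/a^2$, contrary to the choice of
  $K$.
\end{proof}

\end{document}
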